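\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Th}{\hat{T}}
\newcommand{\xb}{\bar{x}}
\newcommand{\pD}{{}^{p}\mathcal{D}}
\newcommand{\pH}{{}^{p}H}
\newcommand{\dv}{\underline{\dim}\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Up}{Up}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\pr}{pr}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
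\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The $K(\pi,1)$ conjecture for double affine and extended Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove van der Lek's $K(\pi,1)$ conjecture for the extended Artin group of an arbitrary generalised Cartan matrix. In affine types these are double affine Artin groups, for which the conjecture was known in types $A$ and $C$. It follows that the elliptic arrangement of every finite root system has aspherical complement. We first let the group act on coherent sheaves over a surface containing a configuration of $(-2)$-curves. On each subdiagram of finite type we then exchange the Bernstein presentation for a Coxeter presentation, and sheaves for modules over an affine preprojective algebra. This controls the descending links of a height function on the poset of spherical cosets.
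\end{abstract}

\tableofcontents

\section{Introduction}

The Artin group of a Coxeter group $W$ is the fundamental group of the space of regular $W$-orbits in a complexified Tits cone, and the classical $K(\pi,1)$ conjecture predicts that this space is aspherical. Deligne \cite{Del} proved this for finite $W$, and Paolini and Salvetti \cite{PS} for affine $W$. A proof in all finite ranks has recently been announced in \cite{Ope}.

When $W$ is the Weyl group of a generalised Cartan matrix, one can enlarge it by the coroot lattice $Q^{\vee}$. Looijenga \cite{Loo1,Loo2} studied the action of $W\ltimes Q^{\vee}$ on the complexified Tits cone in order to describe the deformations of simple elliptic and cusp singularities. Van der Lek \cite{Lek} computed the fundamental group of the regular orbit space, called it an \emph{extended Artin group}, and conjectured that this space is aspherical too. For affine matrices his groups are double affine Artin groups, whose quotients include Cherednik's double affine Hecke algebras \cite{IS}.

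Much less is known about this second conjecture. For matrices of finite type it is the theorem of Paolini and Salvetti. In general $W\ltimes Q^{\vee}$ is not a Coxeter group, so \cite{Ope} does not apply. The best result that we know of is the recent preprint \cite{AC}, which settles types $A_{n}^{(1)}$ and $C_{n}^{(1)}$ using fibrations over configuration spaces. This leaves open, for example, the types $E_{6}^{(1)}$, $E_{7}^{(1)}$ and $E_{8}^{(1)}$ attached to simple elliptic singularities.

Our aim is to prove van der Lek's conjecture for every generalised Cartan matrix, symmetrizable or not (Theorem~\ref{main}). In particular all extended Artin groups are torsion-free, and the elliptic arrangement of any finite root system has aspherical complement (Corollary~\ref{elliptic}).

The strategy has a parallel in work of Laurie \cite{Lau}, who let groups of this kind act on quantum toroidal algebras and other quantum affinizations. He controls such an action by restricting it to subdiagrams of finite type. There the lattice and the braid generators form an affine braid group, and the loop presentation of the algebra can be exchanged for a finite Drinfeld--Jimbo presentation. We make a similar exchange for an action on a category. Coherent sheaves play the part of the loop presentation, and modules over an affine preprojective algebra play the part of the Drinfeld--Jimbo presentation. The Coxeter generators bring with them a partial order which is invisible in the Bernstein presentation, and all our connectivity arguments rest on it.

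We take from \cite{Ope} the idea of measuring spherical cosets by harmonic heights, although we use no result from that paper. Sections~\ref{heights} and~\ref{alcoves} adapt this idea, and we claim no novelty for what they say about ordinary Artin groups. The polytopes that we use are variants of those of Baumann, Kamnitzer and Tingley \cite{BKT}, and the Morse theory is in the style of Bestvina and Brady \cite{BB}. The new difficulty is that our local groups are affine rather than spherical Artin groups. They are not lattices, and the relevant links lie at infinity in their coset complexes. This is dealt with in Section~\ref{infinity}.

Section~\ref{prelim} fixes notation and reduces the conjecture to the contractibility of a poset of cosets. In Section~\ref{action} we construct the action on sheaves (Proposition~\ref{acts}). Section~\ref{heights} isolates two local conditions under which a height function controls the topology of such a poset (Proposition~\ref{morse}). We verify them on connected subdiagrams of finite type in Section~\ref{affine} (Proposition~\ref{local}). The main theorem and its corollaries are deduced in Section~\ref{extended}.

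\section{Preliminaries}\label{prelim}

\subsection{Extended Artin groups}

Let $(a_{ij})_{i,j\in I}$ be a generalised Cartan matrix with $I$ finite. Fix a real realization $V$, with linearly independent coroots $\alpha_{i}^{\vee}\in V$ and linearly independent roots $\alpha_{j}\in V^{*}$ such that $\alpha_{j}(\alpha_{i}^{\vee})=a_{ij}$. Write $W$ for the Weyl group, $m_{ij}$ for the order of $s_{i}s_{j}$, $\Phi$ for the set of real roots and $Q^{\vee}$ for the coroot lattice. We identify $\R^{I}$ with the span of the $\alpha_{i}$, and compare its elements coordinatewise.

A subset $T\subset I$ is \emph{spherical} if $W_{T}$ is finite. We need two facts from \cite[Chapter 4]{Kac}.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} If $T$ is connected and some $x\in\R_{\geq0}^{T}$ satisfies $\sum_{j\in T}a_{ij}x_{j}\geq0$ for all $i\in T$, with at least one strict inequality, then $T$ is spherical.
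\item\label{V2} If $T$ is connected and spherical then $(a_{ij})_{i,j\in T}^{-1}$ has positive entries.
\end{enumerate}

Let $\U\subset V$ be the interior of the Tits cone. The group $\widetilde{W}=W\ltimes Q^{\vee}$ acts freely and properly on
\[
Y=\{\zeta\in V+\sqrt{-1}\,\U \;:\; \alpha(\zeta)\notin\Z\text{ for all }\alpha\in\Phi\}.
\]

\begin{defn}
The \emph{extended Artin group} $G$ is generated by elements $\sigma_{i}$ ($i\in I$) and a lattice $\Lambda=\{X_{\lambda}:\lambda\in Q^{\vee}\}$, subject to
\begin{itemize}
\item $\sigma_{i}\sigma_{j}\sigma_{i}\cdots=\sigma_{j}\sigma_{i}\sigma_{j}\cdots$ with $m_{ij}$ factors on each side, if $m_{ij}<\infty$,
\item $\sigma_{i}X_{\lambda}=X_{\lambda}\sigma_{i}$ if $\alpha_{i}(\lambda)=0$,
\item $\sigma_{i}^{-1}X_{\lambda}\sigma_{i}^{-1}=X_{s_{i}\lambda}$ if $\alpha_{i}(\lambda)=1$.
\end{itemize}
\end{defn}

Van der Lek \cite{Lek} proved that $\pi_{1}(Y/\widetilde{W})\cong G$, where $X_{\lambda}$ is represented by a straight path and $\sigma_{i}$ by a half turn around $\alpha_{i}=0$. His conjecture states that $Y$ is aspherical.

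For spherical $T$ let $G_{T}$ be the subgroup generated by $\Lambda$ and the $\sigma_{i}$ with $i\in T$. A \emph{spherical coset} is a coset $G_{T}g$ together with its \emph{type} $T$. These form a poset $\Pc$ under simultaneous inclusion of cosets and types. We identify posets with their order complexes. The next result follows the argument of Charney and Davis \cite{CD} for Artin groups.

\begin{prop}\label{nerve}
The universal cover $\widetilde{Y}$ of $Y$ is homotopy equivalent to $\Pc$.
\end{prop}

\begin{proof}
For a facet $F$ of $\U$, let $\U_{F}$ be the open convex set of points of $\U$ at which every root that is positive on $F$ is positive. Put $Y_{F}=Y\cap(V+\sqrt{-1}\,\U_{F})$. Let $Y_{F}'\subset V\otimes\C$ be the complement of the hyperplanes $\alpha=n$, where $n\in\Z$ and $\alpha$ runs over the finite root system vanishing on $F$. Then $Y_{F}\subset Y\subset Y_{F}'$.

Both $Y_{F}$ and $Y_{F}'$ project linearly, with convex fibres, onto the same product of complexified affine Weyl arrangement complements. So $Y_{F}\to Y_{F}'$ is a homotopy equivalence, and $\pi_{1}(Y_{F})\to\pi_{1}(Y)$ is injective. Affine Weyl arrangement complements are aspherical \cite{PS}. Hence each component of the preimage of $Y_{F}$ in $\widetilde{Y}$ is contractible.

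These components form an open cover, and among those containing a given point there is a smallest. Therefore $\widetilde{Y}$ is homotopy equivalent to their poset. If $F$ is the standard facet of type $T$, then van der Lek's theorem for the root basis indexed by $T$ shows that the standard component over $Y_{F}$ has stabiliser $G_{T}$. This identifies the poset with $\Pc$.
\end{proof}

\subsection{Affine braid groups}\label{affbraid}

Suppose that $T$ is connected and spherical, with highest root $\varphi$ and coroot lattice $Q_{T}^{\vee}$. Let $\Th=T\sqcup\{0\}$ be its untwisted affine diagram, with $\alpha_{0}=\delta-\varphi$ and Weyl group $W_{\Th}=W_{T}\ltimes Q_{T}^{\vee}$. The \emph{level} of a functional $\theta$ on $\R^{\Th}$ is $\theta(\delta)$. The open Tits cone consists of the functionals of positive level, and those of level zero form $Q_{T}^{\vee}\otimes\R$. A level zero functional is called dominant if it is non-negative on the $\alpha_{i}$ with $i\in T$.

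Let $\B$ be the Artin group of $\Th$. Write $\sigma_{w}$ for the positive lift of $w\in W_{\Th}$, and $\B_{K}$ for the subgroup generated by the $\sigma_{j}$ with $j\in K\subset\Th$. By the comparison of the Coxeter and Bernstein presentations \cite[Chapters 2--3]{Mac}, there is a homomorphism $\B\to G_{T}$ with $\sigma_{0}\mapsto X_{\varphi^{\vee}}\sigma_{s_{\varphi}}^{-1}$ and
\begin{equation}\label{translation}
\sigma_{vt_{\lambda}}\mapsto\sigma_{v}X_{\lambda}\qquad(v\in W_{T},\ \lambda\in Q_{T}^{\vee}\text{ dominant}).
\end{equation}
We omit this homomorphism from the notation. The relations of $G$ show that $\Lambda$ normalises its image, so $G_{T}=\Lambda\B$.

\begin{lem}\label{bernstein}
Suppose that $\alpha_{j}$, with $j\in\Th$, is positive on the level zero Weyl chamber of $v\in W_{T}$. Let $v'$ label the image of this chamber under $s_{j}$. Then $\sigma_{j}\sigma_{v}\in\sigma_{v'}\Lambda$. Moreover, if $i\in T$ and $v\in W_{T}$ satisfy $v\alpha_{i}=\varphi$, then $\sigma_{0}=\sigma_{v}X_{\alpha_{i}^{\vee}}\sigma_{i}^{-1}\sigma_{v}^{-1}$.
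\end{lem}

\begin{proof}
For sufficiently dominant $\lambda$, the element $s_{j}vt_{\lambda}=v't_{\lambda+\nu}$ is longer than $vt_{\lambda}$, and $\lambda+\nu$ is dominant. So $\sigma_{j}\sigma_{v}=\sigma_{v'}X_{\nu}$ by \eqref{translation}. For the last claim take $j=0$ and the chamber of $vs_{i}$. Then $v'=v$ and $\nu=\alpha_{i}^{\vee}$.
\end{proof}

Order $\B$ by declaring $b\leq b'$ if $b'b^{-1}$ is a positive word. We use the following facts \cite{BS,Del,Par}.
\begin{itemize}
\item The elements $\sigma_{i}b$ and $\sigma_{j}b$ have an upper bound if and only if $m_{ij}<\infty$. In that case their join is $\sigma_{w}b$, with $w$ the longest element of $W_{\{i,j\}}$.
\item For $K\neq\Th$ each coset $\B_{K}b$ is a lattice, and its joins are joins in $\B$.
\end{itemize}
A subset of $\B$ is \emph{connected} if it is so in the Cayley graph with edges $\{b,\sigma_{j}b\}$. It is \emph{directed} if any two of its elements have an upper bound in it.

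\section{An action on coherent sheaves}\label{action}

We begin by unfolding the Dynkin diagram. Take countably infinite sets $R_{i}$ for $i\in I$, and call them \emph{blocks}. For each pair $i\neq j$ with $a_{ij}\neq0$, cover $R_{i}\sqcup R_{j}$ by disjoint complete bipartite graphs, each having $-a_{ij}$ vertices in $R_{i}$ and $-a_{ji}$ vertices in $R_{j}$. Thus every vertex of $R_{j}$ has exactly $-a_{ij}$ neighbours in $R_{i}$. Finally add a vertex $\infty$, joined to one vertex of each block.

Plumb neighbourhoods of the zero section of $T^{*}\mathbb{P}^{1}$ along this graph, exchanging base and fibre coordinates by $(z,\xi)\mapsto(\xi,-z)$. The result is a holomorphic symplectic surface $\Sigma$ containing $(-2)$-curves $\Gamma_{r}$, whose dual graph is the given one. The locally finite divisors $\Gamma_{i}=\sum_{r\in R_{i}}\Gamma_{r}$ satisfy
\begin{equation}\label{intersection}
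-\Gamma_{i}\cdot\Gamma_{s}=a_{ij}\quad(s\in R_{j}),\qquad\Gamma_{i}\cdot\Gamma_{\infty}=1.
\end{equation}

Let $\D$ be the bounded derived category of $\Oc_{\Sigma}$-modules whose cohomology sheaves are coherent and supported on finitely many of the $\Gamma_{r}$. The sheaves $\Oc_{r}(n)=\Oc_{\Gamma_{r}}(n)$ are spherical. By Seidel and Thomas \cite{ST}, each spherical object $S$ defines an autoequivalence
\[
\Tw_{S}(A)=\operatorname{Cone}\bigl(\Hom^{*}(S,A)\otimes S\to A\bigr).
\]
Two twists commute if $\dim\Hom^{*}(S,S')=0$, and satisfy the braid relation of length three if this dimension is $1$.

\begin{prop}\label{acts}
The group $G$ acts on the isomorphism classes of objects of $\D$ via
\[
\sigma_{i}\mapsto\prod_{r\in R_{i}}\Tw_{\Oc_{r}(-1)},\qquad X_{\lambda}\mapsto-\otimes\Oc\Bigl(\sum\nolimits_{i}\lambda_{i}\Gamma_{i}\Bigr)\quad\text{for }\lambda=\sum\nolimits_{i}\lambda_{i}\alpha_{i}^{\vee}.
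\]
\end{prop}

\begin{proof}
The factors of the product commute, and only finitely many of them affect a given object. If $m_{ij}=3$, $4$ or $6$, then the graph on $R_{i}\sqcup R_{j}$ is a disjoint union of diagrams of type $A_{2}$, $A_{3}$ or $D_{4}$. These have Coxeter number $m_{ij}$, so on each of them both sides of the braid relation are reduced words for the longest element. The case $m_{ij}=2$ is clear.

By \eqref{intersection}, the line bundle of $X_{\lambda}$ has degree $-\alpha_{i}(\lambda)$ on the curves of $R_{i}$. This gives the commutation relation. The remaining relation follows from the identity
\begin{equation}\label{IU}
\Tw_{\Oc_{r}(-2)}\Tw_{\Oc_{r}(-1)}\cong-\otimes\Oc(\Gamma_{r})
\end{equation}
of Ishii and Uehara \cite{IU}, which holds on any complex surface for the following reason. The left side sends $\Oc_{r}(-1)$ to $\Oc_{r}(-3)$ and $\Oc_{r}$ to $\Oc_{r}(-2)$, and hence sends points to points. Its Fourier--Mukai kernel is therefore a line bundle on the graph of an automorphism. It is the identity away from $\Gamma_{r}$, so it is the tensor product with some $\Oc(m\Gamma_{r})$, and comparing degrees gives $m=1$.
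\end{proof}

For $A\in\D$ let $x(A)\in\Z^{I}$ have as its $i$th coordinate the total coefficient in $c_{1}(A)$ of the curves of $R_{i}$. We follow the orbit of the single sheaf $\Oc_{\infty}=\Oc_{\Gamma_{\infty}}$. For $k\geq0$ put
\[
G^{\leq k}=\{g\in G:g\Oc_{\infty}\in\D^{\leq k}\},\qquad x^{k}(g)=x\bigl(H^{k}(g\Oc_{\infty})\bigr)\in\Z_{\geq0}^{I}.
\]
Away from the curves indexed by $T$, the group $G_{T}$ only tensors with line bundles. So $x^{k}_{j}$ is constant on the cosets of $G_{T}$ when $j\notin T$. For the same reason $\Gamma_{\infty}$ has multiplicity $\delta_{k0}$ in $H^{k}(g\Oc_{\infty})$, whence
\begin{equation}\label{degree}
-\Gamma_{i}\cdot c_{1}\bigl(H^{k}(g\Oc_{\infty})\bigr)=\sum_{j\in I}a_{ij}x_{j}^{k}(g)-\delta_{k0}.
\end{equation}

\section{Harmonic heights}\label{heights}

We shall apply the results of this section to both $G$ and $\B$, so we work abstractly. A \emph{height datum} for the matrix $(a_{ij})$ consists of
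\begin{itemize}
\item a group $G$, with subgroups $G_{T}$ for spherical $T$ which increase with $T$,
\item a subset $\A\subset G$ and a number $\rho\in\{0,1\}$,
\item a function $x:\A\to\Z_{\geq0}^{I}$ such that $x_{j}$ is constant on $\A\cap G_{T}g$ when $j\notin T$.
\end{itemize}
Let $\Pc(\A)$ be the poset of spherical cosets meeting $\A$, and put $\ell_{i}(x)=\sum_{j}a_{ij}x_{j}-\rho$.

For $C\in\Pc(\A)$ of type $T$, let $\xb(C)\in\R^{I}$ be the unique vector which agrees outside $T$ with the values of $x$ on $\A\cap C$ and has $\ell_{i}(\xb(C))=0$ for all $i\in T$. It is non-negative by \ref{V2}. The \emph{height} of $C$ is $h(C)=\sum_{i}\xb_{i}(C)$, a non-negative rational number with bounded denominator. If $D=G_{J}g\subset C=G_{T}g$ with $g\in\A$, then solving the defining equations and using \ref{V2} gives
\begin{equation}\label{difference}
h(D)-h(C)=\sum_{j\in T\setminus J}\kappa_{j}\bigl(x_{j}(g)-\xb_{j}(C)\bigr)=\sum_{j\in T\setminus J}\kappa_{j}'\,\ell_{j}(\xb(D))
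\end{equation}
for some positive constants $\kappa_{j}$ and $\kappa_{j}'$.

A \emph{negative vertex} of $C$ is a coset $G_{T\setminus\{i\}}g$ with $i\in T$, $g\in\A\cap C$ and $x_{i}(g)<\xb_{i}(C)$. Two of them are \emph{adjacent} if they share an element of $\A$. Consider the following conditions on every $C\in\Pc(\A)$.
\begin{enumerate}
\item[(C)] The graph of negative vertices of $C$ is connected or empty.
\item[(K)] If $D\subset C$ lies in $\Pc(\A)$, $\xb(D)=\xb(C)$ and $x\geq\xb(C)$ on $\A\cap D$, then $x\geq\xb(C)$ on $\A\cap C$.
\end{enumerate}
We call $C$ \emph{minimal} if no element of $\Pc(\A)$ comparable to it has smaller height.

\begin{prop}\label{morse}
Suppose that a height datum satisfies {\upshape(C)}.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $\rho=1$, then each component of $\Pc(\A)$ is contractible and contains at most one coset of type $\emptyset$ and height zero.
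\item Suppose that $\rho=0$ and {\upshape(K)} holds. Then the cosets of height zero include into $\Pc(\A)$ by a homotopy equivalence onto a union of components. This union contains no minimal coset of positive height.
\end{enumerate}
\end{prop}

\begin{proof}
Build $\Pc(\A)$ by adding cosets in order of increasing height, taking larger types first among cosets of equal height. A coset $C$ of type $T$ is attached along its descending link. This is the join of
\[
\N(C)=\{D\subsetneq C:h(D)<h(C)\}\quad\text{and}\quad\N^{+}(C)=\{C'\supsetneq C:h(C')\leq h(C)\}.
\]

\emph{The poset $\N^{+}(C)$.} Its elements are determined by their types. Let $T^{+}\supset T$ be the set of $i\in I$ with $\ell_{i}(\xb(C))\geq0$. By \eqref{difference}, intersecting types with $T^{+}$ is a deformation retraction of $\N^{+}(C)$ onto the poset of spherical $T'$ with $T\subsetneq T'\subset T^{+}$.

If $\rho=1$ then $T^{+}$ is spherical by \ref{V1}, so $\N^{+}(C)$ is contractible or empty. If $\ell_{i}(\xb(C))>0$ for some $i$, then \ref{V1} shows that $T'\cup\{i\}$ is spherical whenever $T'\subset T^{+}$ is. In that case $\N^{+}(C)$ is contractible. By \eqref{difference}, this last case occurs exactly when $C$ lies in a coset of smaller height.

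\emph{The poset $\N(C)$.} We show by induction on $|T|$ that it is contractible or empty. Build it up in the same order. The descending link of $D$ is the join of $\N(D)$ with the part of $\N^{+}(D)$ lying in $C$. The first factor is contractible or empty by induction. The second is contractible or empty by the retraction above, since all subsets of $T$ are spherical. Hence every component of $\N(C)$ is contractible.

By \eqref{difference}, each element of $\N(C)$ lies in a negative vertex, and the negative vertices belong to $\N(C)$. Two adjacent ones, $G_{T\setminus\{i\}}g$ and $G_{T\setminus\{j\}}g$, both contain $G_{T\setminus\{i,j\}}g\in\N(C)$. So $\N(C)$ is connected or empty by (C).

When $\rho=1$ all descending links are therefore contractible or empty. Each component is then contractible and contains exactly one coset with empty descending link. A coset of type $\emptyset$ and height zero has $T^{+}=\emptyset$, so its link is empty. This proves (i).

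Now let $\rho=0$. We have shown that non-minimal cosets have contractible descending links. We claim that if $D\subsetneq C$ have equal heights, then both or neither are minimal. If $\xb(D)\neq\xb(C)$, then \eqref{difference} gives a negative vertex of $C$ containing $D$, so neither is minimal. Suppose that $\xb(D)=\xb(C)=\xb$. Each of the two lies in a lower coset exactly when some $\ell_{i}(\xb)>0$. Each contains a lower coset exactly when $x\geq\xb$ fails somewhere on it, and these two conditions are equivalent by (K). This proves the claim.

So for every $t>0$, the minimal cosets of height $t$ form a union of components of $\{h\leq t\}$. The rest of $\{h\leq t\}$ is obtained from $\{h<t\}$ by attaching cones along contractible subcomplexes. Part (ii) follows.
\end{proof}

\section{The affine situation}\label{affine}

Throughout this section we fix a connected spherical subset $T$, an integer $k\geq0$ and an element $g_{0}\in G^{\leq k}$. Put $A=g_{0}\Oc_{\infty}$ and $C=G_{T}g_{0}$. We use the height datum $(G^{\leq k},x^{k})$ with $\rho=\delta_{k0}$, and abbreviate $x=x^{k}$ and $\xb=\xb(C)$. Let $\xb_{T}\in\R^{T}$ be the restriction of $\xb$ to $T$.

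\subsection{From sheaves to modules}

Consider the graph on $R_{T}=\bigsqcup_{i\in T}R_{i}$. Choose a positive vector $(n_{i})_{i\in T}$ with $\sum_{i}n_{i}a_{ij}>0$ for all $j\in T$. Giving the vertices of $R_{i}$ weight $n_{i}$ shows that the spectral radii of all finite subgraphs are bounded away from $2$. Hence every component is a finite diagram of type $ADE$. Let $R_{0}$ be the set of components.

Let $s_{i}$ act on the unfolded root lattice by the product of the reflections in $R_{i}$. Then $\pr:\alpha_{r}\mapsto\alpha_{i}$ (for $r\in R_{i}$) and $\alpha_{i}^{\vee}\mapsto\sum_{r\in R_{i}}\alpha_{r}$ are both equivariant. Every positive root of $R_{T}$ changes sign under the longest element of $W_{T}$. It is therefore $W_{T}$-conjugate to a simple root, and projects to a root.

Choose $i\in T$ and $v\in W_{T}$ with $v\alpha_{i}=\varphi$. For $r\in R_{i}$, the root $v\alpha_{r}$ has the largest possible height, so it is the highest root $\varphi_{c}$ of its component $c$. Thus each component contains exactly one $r\in R_{i}$, and
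\begin{equation}\label{highest}
\pr(\varphi_{c})=\varphi,\qquad\varphi^{\vee}\mapsto\sum_{c\in R_{0}}\varphi_{c}.
\end{equation}
Add an affine vertex to each component, and regard $R_{0}$ as the block formed by these vertices. By \eqref{highest} the result is an unfolding of $\Th$, and $\pr$ is equivariant for $W_{\Th}$. As $\pr$ preserves the signs of roots, a reduced word in $W_{\Th}$ unfolds to a reduced word in each component.

Let $Z_{T}$ be the union of the curves of $R_{T}$, and let $f$ be the map contracting its components to Kleinian singularities. We use the following two groups of results.

\medskip\noindent\emph{The McKay correspondence} \cite{KV,Bri,VdB}. There is a perverse t-structure on $\D$, with heart $\Hc$, obtained by tilting at the torsion class of sheaves killed by $R^{1}f_{*}$. An object $A'$ lies in $\pD^{\leq k}$ if and only if $A'\in\D^{\leq k}$ and $R^{1}f_{*}H^{k}(A')=0$. If moreover $R^{1}f_{*}H^{k-1}(A')=0$, then $\pH^{k}(A')=H^{k}(A')$.

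Completion at the singular point $c$ is a t-exact functor to complexes of finitely generated modules over the completed affine preprojective algebra $\Pi_{c}$. It preserves morphisms to and from objects supported over $c$, and identifies those in $\Hc$ with the modules of finite length. The simple objects are $S_{r}=\Oc_{r}(-1)$ for $r\in R_{T}$, and $S_{c}=\omega_{Z_{c}}[1]$ for $c\in R_{0}$, where $Z_{c}$ is the fundamental cycle.

\medskip\noindent\emph{Tilting ideals} \cite{IR,BIRS,BKT}. The algebra $\Pi_{c}$ is noetherian and $2$-Calabi--Yau. The functor $\Tw_{S_{r}}^{-1}$ corresponds to the derived tensor product with the annihilator of $S_{r}$. Along a reduced word these functors compose to $\af\otimes^{L}-$, where $\af$ is the product of the annihilators. This ideal has projective dimension at most one, and $\Pi_{c}/\af$ has finite length, with composition factors indexed by letters of the word. The kernels of $\af\otimes-$ and $\Tor_{1}(\af,-)$ form a torsion pair in the category of finite length modules.

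\medskip
Each object meets only finitely many components. We treat them all at once, writing $\Pi$ for the family of algebras, and $\af_{w}$ for the ideal given by unfolding a reduced word for $w\in W_{\Th}$. We use the same letter for an object of $\Hc$ and its completion. For a module $N$ of finite length, $\dv N\in\Z_{\geq0}^{\Th}$ counts the composition factors in each block. We say that $N$ is \emph{supported on} $K\subset\Th$ if $\dv N\in\Z^{K}$.

The Calabi--Yau property gives $\Ext^{1}(\af_{w},M)\cong\Hom(M,\Pi/\af_{w})^{*}$. Hence for any module $M$,
\begin{equation}\label{up}
R\Hom(\af_{w},M)\text{ is a module}\iff\Hom(M,\Pi/\af_{w})=0.
\end{equation}
It also shows that $\Tor_{1}(\af_{w},M)=\Tor_{2}(\Pi/\af_{w},M)$ depends only on the largest finite length submodule of $M$.

\begin{lem}\label{zero}
The element $\sigma_{0}$ acts by $\prod_{c\in R_{0}}\Tw_{S_{c}}$. Consequently $\sigma_{w}^{-1}$ corresponds to $\af_{w}\otimes^{L}-$ for all $w\in W_{\Th}$.
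\end{lem}

\begin{proof}
Take $i$ and $v$ as above. By Lemma~\ref{bernstein} and \eqref{IU}, $\sigma_{0}$ is the product of the twists along the objects $\sigma_{v}\Oc_{r}(-2)[1]$ with $r\in R_{i}$. The object $\Oc_{r}(-2)[1]$ lies in $\Hc$, and has no non-zero map to any $\Oc_{s}(-1)$. So its image under $\sigma_{v}$ lies in $\Hc$ by \eqref{up}. Its class is $v(\delta-\alpha_{r})=\delta-\varphi_{c}$, so it is the simple object $S_{c}$.
\end{proof}

Suppose that $A'\in\D$ has the same multiplicities as $H^{k}(A)$ along all curves outside $Z_{T}$. Then we set
\[
u(A')=x(A')-\xb+\chi(A')\,\delta\ \in\R^{\Th}.
\]
Adding the class of a finite length module $N$ changes $u$ by $\dv N$, because $\chi(S_{r})=0$ and $\chi(S_{c})=1$. Riemann--Roch gives $\chi(S,A')=-c_{1}(S)\cdot c_{1}(A')$. Combining this with \eqref{degree} and \eqref{highest} yields
\begin{equation}\label{euler}
\sum_{r\in R_{j}}\chi(S_{r},A')=\langle\alpha_{j}^{\vee},u(A')\rangle,\qquad u(\sigma_{j}A')=s_{j}u(A')\qquad(j\in\Th).
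\end{equation}

For any integer $l$ put $\A_{l}=\{b\in\B:bA\in\pD^{\leq l}\}$, and let $\A=\A_{k}$. For $b\in\A$ we call $M(b)=\pH^{k}(bA)$ the \emph{top layer}, and write $u(b)=u(M(b))$.

\begin{lem}\label{layers}
Let $b\in\A$, $K\subset\Th$ and $w\in W_{\Th}$.
\begin{enumerate}[label=\upshape(\roman*)]
\item We have $\sigma_{w}^{-1}b\in\A$ and $u(\sigma_{w}^{-1}b)=w^{-1}u(b)+\dv\Tor_{1}(\af_{w},M(b))$. In particular $\sigma_{j}^{-1}$ changes only the $j$th coordinate of $u$.
\item We have $\sigma_{w}b\in\A$ if and only if $\Hom(M(b),\Pi/\af_{w})=0$. In particular, if $\sigma_{j}b\in\A$ for all $j\in K$, then $\sigma_{w}b\in\A$ for all $w\in W_{K}$.
\item If $\sigma_{j}b\in\A$ then $u(\sigma_{w}^{-1}\sigma_{j}^{-1}b)\geq u(\sigma_{w}^{-1}b)$.
\item If $w\in W_{K}$ and $\theta$ is non-negative on all simple roots, then
\[
\theta\bigl(u(\sigma_{w}^{-1}b)\bigr)=\max_{N}\,(w\theta)\bigl(u(b)-\dv N\bigr),
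\]
where $N$ runs over the finite length submodules of $M(b)$ supported on $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $M=M(b)$. The functor $\af_{w}\otimes^{L}-$ is right t-exact, so $\sigma_{w}^{-1}b\in\A$ and its top layer is $\af_{w}\otimes M$. Now (i) follows from \eqref{euler}, and (ii) from \eqref{up}.

In (iii), $M$ has no simple quotient in the block $R_{j}$. So $\af_{s_{j}}\otimes M\to M$ is surjective with kernel of finite length, and this remains true after applying $\af_{w}\otimes-$.

For (iv), the surjection $\af_{w}\otimes M\to\af_{w}\otimes(M/N)$ and the formula in (i) for $M/N$ give $u(\sigma_{w}^{-1}b)\geq w^{-1}(u(b)-\dv N)$. Now let $N$ be the torsion part, for the torsion pair of $\af_{w}$, of the largest finite length submodule of $M$. Then $\af_{w}\otimes N=0$ and $\Tor_{1}(\af_{w},M/N)=0$, so equality holds. This $N$ is annihilated by $\af_{w}$, and is therefore supported on $K$.
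\end{proof}

\subsection{Cosets in the affine braid group}\label{alcoves}

Let $\A'$ be either $\A$, or the set $\{b\in\B:b\leq b_{1}\}$ for some $b_{1}\in\A$. Let $E$ be a coset of $\B_{K}$ meeting $\A'$, where $K=\Th$ is allowed only in the second case.

The set $E\cap\A'$ is directed. In the second case this is clear from Section~\ref{affbraid}. In the first, take $b,b'\in E\cap\A$ with a lower bound $b_{0}\in E$, and induct on the length from $b_{0}$ to $b\vee b'$. We may assume that $\sigma_{i}b_{0}\leq b$ and $\sigma_{j}b_{0}\leq b'$. Then $b''=\sigma_{i}b_{0}\vee\sigma_{j}b_{0}$ lies in $\A$ by Lemma~\ref{layers}(ii). By induction so does $b\vee b''$, and then so does $(b\vee b'')\vee b'$.

Fix $z\in\R^{\Th}$ which agrees outside $K$ with the values of $u$ on $E\cap\A'$, and has $\langle\alpha_{j}^{\vee},z\rangle=0$ for all $j\in K$. It is unique if $K\neq\Th$. For $b\in E\cap\A'$, let $P^{E}(b)\subset\R^{K}$ be the convex hull of the points $u(b)-z-\dv N$, with $N$ as in Lemma~\ref{layers}(iv). This is a polytope because $M(b)$ is noetherian. A composition series of the largest such $N$ shows that its affine span is parallel to a coordinate subspace.

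Let $F_{b}^{E}$ be the support function of $P^{E}(b)$. Take a point $w\theta$ of the open Tits cone of $W_{K}$, where $\theta$ lies in the closed fundamental chamber and has stabiliser $W_{J}$. By Lemma~\ref{layers}(iv),
\begin{equation}\label{support}
F_{b}^{E}(w\theta)=\theta\bigl(u(\sigma_{w}^{-1}b)-z\bigr).
\end{equation}
We attach to this point the coset $E(b,w\theta)=\B_{J}\sigma_{w}^{-1}b$.

Now suppose that $\sigma_{j}b\in E\cap\A'$, and that a point $\theta$ of the Tits cone has $\theta(\alpha_{j})\geq0$. Then $\theta$ lies in the closed chamber of some $w$ with $s_{j}w>w$, and $\sigma_{s_{j}w}^{-1}\sigma_{j}b=\sigma_{w}^{-1}b$. Together with Lemma~\ref{layers}(iii) this gives
\begin{equation}\label{fold}
E(\sigma_{j}b,s_{j}\theta)=E(b,\theta),\qquad F^{E}_{\sigma_{j}b}(s_{j}\theta)=F^{E}_{b}(\theta)\leq F^{E}_{b}(s_{j}\theta).
\end{equation}

Call $b$ \emph{unstable} if $F_{b}^{E}$ takes a negative value on the Tits cone. By \eqref{fold}, the unstable elements are closed upwards in $E\cap\A'$. Call a coset $\B_{J}e\subset E$ with $J\subsetneq K$ and $e\in\A'$ \emph{inert} if $u_{j}(e)=z_{j}$ for all $j\notin J$, and $u\geq z$ on $\B_{J}e\cap\A'$.

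\begin{lem}\label{ordinary}
\begin{enumerate}[label=\upshape(\roman*)]
\item Suppose that $K\neq\Th$. Consider the cosets $\B_{K\setminus\{j\}}b$ with $b\in E\cap\A'$ and $u_{j}(b)<z_{j}$, and join two of them if they share an element of $\A'$. This graph is connected or empty.
\item If $E$ contains an inert coset, then no element of $E\cap\A'$ is unstable.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $b$ be unstable. The set $\{F_{b}^{E}<0\}$ is convex, and $F_{b}^{E}$ is linear on chambers. Hence the vertices of our graph of the form $E(b,\theta)$ all lie in one component. By \eqref{fold}, this component does not change when $b$ is replaced by $\sigma_{j}b\in E\cap\A'$. Every vertex arises from some unstable $b$, and $E\cap\A'$ is directed, so there is at most one component.

(ii) We induct on $|K|$. Say that $b$ is \emph{good} if some $E(b,\theta)$ is inert. In that case $F_{b}^{E}$ has the local minimum $0$ at $\theta$, by \eqref{support}. By convexity, a good element is not unstable. Good elements exist and $E\cap\A'$ is directed. So it suffices to show that if $b$ is good and $\sigma_{j}b\in E\cap\A'$, then $\sigma_{j}b$ is good.

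Let $E(b,\theta)$ be inert. If $\theta(\alpha_{j})\geq0$ we are done by \eqref{fold}. Otherwise it is enough to show that $E(b,s_{j}\theta)$ is inert. We have $0\leq F_{b}^{E}(s_{j}\theta)\leq F_{b}^{E}(\theta)=0$. The zero set $Z$ of $F_{b}^{E}$ in the open Tits cone is a convex union of faces. By the induction hypothesis, inertness of $E(b,\theta')$ is a locally constant function of $\theta'\in Z\setminus\{0\}$. So we are done if $Z\setminus\{0\}$ is connected.

The only remaining case is that $K\neq\Th$ and $Z$ is a line. Then $s_{j}\theta=-\theta$, and $P^{E}(b)$ spans the hyperplane $\langle\alpha_{j}^{\vee},-\rangle=0$ in $\R^{K}$. This must be a coordinate hyperplane, so $j$ has no neighbour in $K$. Hence
\[
E(b,\theta)=\B_{K\setminus\{j\}}\sigma_{j}^{-1}b,\qquad E(b,s_{j}\theta)=\B_{K\setminus\{j\}}b.
\]
Multiplication by $\sigma_{j}^{-1}$ maps the second coset into the first. It preserves $\A'$, and all coordinates of $u$ except the $j$th. Since $u_{j}(b)=z_{j}$, the second coset is inert as well.
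\end{proof}

\begin{cor}\label{connected}
\begin{enumerate}[label=\upshape(\roman*)]
\item Suppose that $H^{k}(A)$ is supported on $Z_{T}$. Then $(\A,u)$ with $\rho=0$ is a height datum for $\B$ satisfying {\upshape(C)} and {\upshape(K)}. Its cosets of height zero are those meeting $\A_{k-1}$.
\item In all cases $\A$ is connected.
\end{enumerate}
\end{cor}

\begin{proof}
In (i) all top layers have finite length and $u(b)=\dv M(b)$. Conditions (C) and (K) are Lemma~\ref{ordinary}. Suppose that $\B_{K}b$ has height zero, with $b\in\A$. Then $M(b)$ is supported on $K$. For the longest element $w\in W_{K}$, Lemma~\ref{layers}(iv) gives $u(\sigma_{w}^{-1}b)=0$, so $\sigma_{w}^{-1}b\in\A_{k-1}$. The converse is clear.

For (ii), part (i) applies with $k$ replaced by any $l>k$. By Proposition~\ref{morse}(ii), each inclusion $\Pc(\A_{l-1})\to\Pc(\A_{l})$ is injective on components. The union of these posets is $\Pc(\B)$, which is connected. Hence $\Pc(\A)$ is connected. Each spherical coset meets $\A$ in a set which is closed downwards in the coset, and so is connected. Therefore $\A$ is connected.
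\end{proof}

\subsection{Passing to infinity}\label{infinity}

We now return to the cosets of $G$. For $b\in\A$, let $P(b)\subset\R^{\Th}$ be the convex hull of the points $u(b)-\dv N$, where $N$ runs over all finite length submodules of $M(b)$. Let $F_{b}$ be its support function. The identities for support functions in \eqref{fold} hold for $F_{b}$, and extend to level zero by continuity.

Let $\eta\neq0$ be dominant of level zero with stabiliser $W_{J}$. For $v\in W_{T}$ and $b\in\B$ we put
\[
D(b,v\eta)=G_{J}\sigma_{v}^{-1}bg_{0}\subset C.
\]

\begin{lem}\label{cusps}
\begin{enumerate}[label=\upshape(\roman*)]
\item For $b\in\A$ and $v,\eta$ as above, $\sigma_{v}^{-1}bg_{0}\in G^{\leq k}$ and
\[
F_{b}(v\eta)=\eta\bigl(x(\sigma_{v}^{-1}bg_{0})-\xb\bigr).
\]
\item If $g\in C\cap G^{\leq l}$, then $g\in\Lambda bg_{0}$ for some $b\in\A_{l}$.
\item If $\eta\neq0$ has level zero and $\eta(\alpha_{j})\geq0$ for some $j\in\Th$, then $D(\sigma_{j}b,s_{j}\eta)=D(b,\eta)$.
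\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda\in Q_{T}^{\vee}$ be strictly dominant. Then $X_{-\lambda}$ is the tensor product with an $f$-ample line bundle $L$. So (ii) follows from $G_{T}=\Lambda\B$ and Serre vanishing. Part (iii) is immediate from Lemma~\ref{bernstein}.

For (i), the object $A'=\sigma_{v}^{-1}bA$ lies in $\pD^{\leq k}\subset\D^{\leq k}$. Let $\theta$ be the level one functional vanishing on $\R^{T}$, so that $\theta\circ u=\chi$. By \eqref{translation}, Lemma~\ref{layers}(iv) and Serre vanishing, for large $n$ we have
\[
F_{b}\bigl(v(\theta+n\lambda)\bigr)=\chi\bigl(\pH^{k}(A'\otimes L^{n})\bigr)=\chi\bigl(H^{k}(A')\otimes L^{n}\bigr).
\]
By \eqref{degree}, the right side is an affine function of $n$ with slope $\lambda(x(\sigma_{v}^{-1}bg_{0})-\xb)$. Dividing by $n$ and taking the limit proves the formula for $\eta=\lambda$. The general case follows by homogeneity and continuity.
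\end{proof}

Let $\G$ be the set of $b\in\A$ for which $F_{b}$ takes a negative value at level zero. By \eqref{fold} it is closed upwards in $\A$. By Lemma~\ref{cusps}, it is non-empty exactly when $C$ has a negative vertex.

We would like to argue as in Lemma~\ref{ordinary}, but $\A$ need not be directed. The next lemma provides a substitute. Put $\Up(b)=\{w\in W_{\Th}:\sigma_{w}b\in\A\}$.

\begin{lem}\label{finite}
If $\xb_{T}\neq0$ and $b\in\A\setminus\G$, then $\Up(b)$ is finite.
\end{lem}

\begin{proof}
Let $b\in\A$ have $\Up(b)$ infinite, and write $M=M(b)$. We show that $b\in\G$.

Take $w\in\Up(b)$ and a finite length quotient $Q$ of $M$. Then $\Hom(Q,\Pi/\af_{w})=0$, so $\sigma_{w}Q$ is a module by \eqref{up}, and $w\,\dv Q\geq0$. Fix $\theta$ in the open fundamental chamber. The functionals $\theta\circ w$ with $w\in\Up(b)$ all have the same level, and form an unbounded set. After rescaling they accumulate at some $\eta\neq0$ of level zero. Thus
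\begin{equation}\label{quotients}
\eta(\dv Q)\geq0\quad\text{for every finite length quotient }Q\text{ of }M.
\end{equation}

Let $B$ be the quotient of $H^{k}(A)$ by its largest subsheaf supported on $Z_{T}$. Then $B\in\Hc$, and $B$ has no non-zero finite length submodule. Also $\Hom(B,S_{r})=0$ for $r\in R_{T}$, and $u(B)\equiv-\xb_{T}$ modulo $\R\delta$. For $v\in W_{T}$, it follows from \eqref{up} that $\sigma_{v}B=\Hom(\af_{v},B)$ is a module. By adjunction it has no non-zero finite length submodule either.

The $W_{T}$-orbit of $\xb_{T}$ spans $\R^{T}$ and sums to zero. So we can choose $v$ with
\[
\eta\bigl(u(\sigma_{v}B)\bigr)=-\eta(v\xb_{T})>0.
\]

Now let $N\subset M$ have finite length, and put $M'=M/N$. The objects $M'$ and $\sigma_{v}B$ are related by a chain of morphisms whose cones are supported on $Z_{T}$. At each singular point, choose an element $p$ of the maximal ideal of the complete local ring which vanishes on no branch of their support. The two modules become isomorphic after inverting $p$. Clearing denominators gives a map of modules $\sigma_{v}B\to M'$ whose kernel and cokernel have finite length, so the kernel is zero.

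Let $Q$ be the cokernel. By \eqref{euler}, $\dv Q$ and $u(M')-u(\sigma_{v}B)$ pair equally with every simple coroot, so they agree modulo $\R\delta$. Hence \eqref{quotients} gives $\eta(u(M'))>0$. This holds for every $N$, so $F_{b}(-\eta)<0$.
\end{proof}

\begin{lem}\label{reach}
Suppose that $\xb_{T}\neq0$ and $\G\neq\emptyset$. Then $\G$ is connected, and every element of $\A$ lies below an element of $\G$.
\end{lem}

\begin{proof}
Let $b\in\A\setminus\G$, and order $\Up(b)$ by comparing the elements $\sigma_{w}b$. Suppose that $s_{i}w$ and $s_{j}w$ both cover $w$ in $\Up(b)$. Then $W_{\{i,j\}}w\subset\Up(b)$ by Lemma~\ref{layers}(ii). Lemma~\ref{finite} forces $m_{ij}<\infty$, so the two covers have an upper bound. A finite poset with a least element and this property has a greatest element. Let $b^{\uparrow}\in\A$ correspond to it. Then for every $w\in\Up(b)$ we have $b^{\uparrow}=\sigma_{w'}\sigma_{w}b$ for some $w'\in W_{\Th}$.

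Fix a component $\G_{0}$ of $\G$. Say that $b\in\A$ is \emph{$n$-close} if $\sigma_{w_{n}}\cdots\sigma_{w_{1}}b\in\G_{0}$ for some $w_{1},\dots,w_{n}\in W_{\Th}$. We claim that if $b$ is $n$-close and $\sigma_{j}b\in\A$, then $\sigma_{j}b$ is $n$-close.

If $b\in\G$, then $b$ and $\sigma_{j}b$ both lie in $\G_{0}$, because $\G$ is closed upwards. Otherwise $n\geq1$ and $\sigma_{w_{1}}b$ is $(n-1)$-close. By induction on $n$, applied one letter at a time, $b^{\uparrow}$ is $(n-1)$-close. Since $b^{\uparrow}=\sigma_{w'}\sigma_{j}b$ for some $w'$, the claim follows.

So the elements of $\A$ lying below $\G_{0}$ are closed under passing to neighbours in $\A$. By Corollary~\ref{connected}(ii) they exhaust $\A$. An element of $\G$ lying below $\G_{0}$ belongs to $\G_{0}$, and therefore $\G=\G_{0}$.
\end{proof}

We also need to move from a zero of $F_{b}$ at infinity to a minimum at finite distance. When $F_{b}\geq0$ at level zero, the polytope $P(b)$ meets $\R\delta$. In that case let $\mu(b)$ be the largest number with $\mu(b)\delta\in P(b)$. An \emph{inversion} of $w$ is a positive root $\beta$ with $w^{-1}\beta<0$.

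\begin{lem}\label{deep}
Let $b\in\A$ have $F_{b}\geq0$ at level zero, and suppose that $F_{b}(\eta)=0$ for some $\eta\neq0$ of level zero. Then there are $K\subsetneq\Th$ and $w\in W_{\Th}$, minimal in $wW_{K}$, with the following properties. Here $e=\sigma_{w}^{-1}b$ and $E=\B_{K}e$.
\begin{enumerate}[label=\upshape(\roman*)]
\item We have $\eta\leq0$ on the inversions of $w$, and $\eta(w\alpha_{j})=0$ for $j\in K$.
\item The vector $z$ attached to $E$ is $\mu(b)\delta$, and $F_{e}^{E}\geq0$.
\item We have $D(e',w^{-1}\eta)=D(b,\eta)$ for all $e'\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\mu=\mu(b)$. The function $\theta\mapsto F_{b}(\theta)-\mu\theta(\delta)$ is non-negative and sublinear. By the maximality of $\mu$, it vanishes at some $\theta$ of level one. It then vanishes at $\theta_{n}=\theta+n\eta$ for all $n\geq0$.

Take $n$ large and generic. Then every positive real root $\beta$ with $\theta_{n}(\beta)\leq0$ has $\eta(\beta)\leq0$, and every real root vanishing at $\theta_{n}$ vanishes at $\eta$. Write $\theta_{n}=w\theta'$, where $\theta'$ lies in the closed fundamental chamber with stabiliser $W_{K}$, and $w$ is minimal in $wW_{K}$. This gives (i).

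By Lemma~\ref{layers}(iv), $u(\sigma_{w'}^{-1}e)\geq\mu\delta$ for all $w'\in W_{K}$, with equality in the coordinates outside $K$. This is (ii). For (iii), apply Lemma~\ref{cusps}(iii) along a reduced word for $w$, and then to the letters in $K$.
\end{proof}

\begin{prop}\label{local}
\begin{enumerate}[label=\upshape(\roman*)]
\item The coset $C$ satisfies {\upshape(C)}.
\item The coset $C$ satisfies {\upshape(K)}.
\item Let $k\geq1$, and let $D\subset C$ be a coset of height zero meeting $G^{\leq k}$. If $C$ meets $G^{\leq k-1}$, then so does $D$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\xb_{T}=0$ then $x\geq\xb$ on $C$, so (i) and (ii) are trivial. For these two parts we may therefore assume that $\xb_{T}\neq0$ and $\G\neq\emptyset$.

\medskip
(i) Let $b\in\G$. By Lemma~\ref{cusps}(i) and the convexity of $F_{b}$, the negative vertices of the form $D(b,\eta)$ lie in one component of the graph. Suppose that $\sigma_{j}b\in\A$. By \eqref{fold}, one of these vertices has $\eta(\alpha_{j})\geq0$. It equals $D(\sigma_{j}b,s_{j}\eta)$ by Lemma~\ref{cusps}(iii), so $b$ and $\sigma_{j}b$ determine the same component. Every negative vertex arises from some $b\in\G$ by Lemma~\ref{cusps}(ii). Since $\G$ is connected by Lemma~\ref{reach}, there is only one component.

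\medskip
(ii) Suppose that $D\subsetneq C$ satisfies the hypotheses of (K). We derive a contradiction with $\G\neq\emptyset$. Whenever $b\in\A$ and $D(b,\eta)=D$, Lemma~\ref{cusps}(i) shows that $F_{b}(\eta)=0$ is a local minimum at level zero. So $F_{b}\geq0$ at level zero.

Such pairs $(b,\eta)$ exist by Lemma~\ref{cusps}(ii). By Lemma~\ref{reach}, one of them has $b\leq b_{1}$ for some $b_{1}\in\G$. Fix $b_{1}$, and choose the pair so that $b$ is maximal subject to $b\leq b_{1}$.

We claim that $\sigma_{l}\sigma_{w}^{-1}b\not\leq b_{1}$ whenever $\eta\leq0$ on the inversions of $w$, $ws_{l}>w$ and $\eta(w\alpha_{l})\geq0$. For $w=1$ this follows from the maximality of $b$ and Lemma~\ref{cusps}(iii). Otherwise take a counterexample with $w$ shortest, and put $e=\sigma_{w}^{-1}b$. Choose $i$ with $ws_{i}<w$. Then $-w\alpha_{i}$ is an inversion, so $\eta(w\alpha_{i})\geq0$. Both $\sigma_{i}e$ and $\sigma_{l}e$ lie below $b_{1}$. Hence $m_{il}<\infty$, and their join lies below $b_{1}$.

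Write $w=w'v$ with $v\in W_{\{i,l\}}$ and $w'$ minimal in its coset. Then $v$ is neither trivial nor longest, so there is $l'\in\{i,l\}$ with $s_{l'}v>v$. We have
\[
\sigma_{l'}\sigma_{w'}^{-1}b=\sigma_{l'}\sigma_{v}e\leq\sigma_{i}e\vee\sigma_{l}e\leq b_{1}.
\]
Moreover $w'\alpha_{l'}=wv^{-1}\alpha_{l'}$ is a non-negative combination of $w\alpha_{i}$ and $w\alpha_{l}$. So $(w',l')$ is a shorter counterexample, which proves the claim.

Now apply Lemma~\ref{deep} to $(b,\eta)$, and let $\A'$ be the set of elements below $b_{1}$. By the claim, $\sigma_{j}e\notin\A'$ for all $j\in K$. Thus $e$ is the greatest element of the directed set $E\cap\A'$. Since $e$ is not unstable for $E$, no element of this set is. Hence $u\geq\mu(b)\delta$ on $E\cap\A'$.

This says that $E$ is an inert coset inside $\B$, for the choice $z=\mu(b)\delta$. By Lemma~\ref{ordinary}(ii), $F_{b_{1}}(\theta)\geq\mu(b)\theta(\delta)$ for all $\theta$ of positive level. By continuity $F_{b_{1}}\geq0$ at level zero, which contradicts $b_{1}\in\G$.

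\medskip
(iii) We may assume that $D\neq C$. As $C$ meets $G^{\leq k-1}$, the sheaf $H^{k}(A)$ is supported on $Z_{T}$, and $\A_{k-1}\neq\emptyset$. So Corollary~\ref{connected}(i) applies, and $0\in P(b)$ for all $b\in\A$.

Consider the pairs $(b,\eta)$ with $b\in\A$ and $D(b,\eta)=D$. For each of them $F_{b}(\eta)=0$, because $D$ has height zero. By Lemma~\ref{deep}(ii), the numbers $\mu(b)\geq0$ have bounded denominators. Choose a pair for which $\mu=\mu(b)$ is least, and let $E$ and $w$ be as in Lemma~\ref{deep}.

For each $e'\in E\cap\A$, the pair $(e',w^{-1}\eta)$ is again of this kind. Hence $u(e')\geq\mu(e')\delta\geq\mu\delta$, and so $E$ contains no lower coset for the height datum $(\A,u)$. Nor does it lie in one, since $\mu\delta$ pairs to zero with every coroot. Thus $E$ is minimal.

The poset $\Pc(\A)$ is connected and contains a coset of height zero. By Proposition~\ref{morse}(ii), $E$ has height zero, so it contains some $e'\in\A_{k-1}$. Then $D=D(e',w^{-1}\eta)$ contains an element $\sigma_{v}^{-1}e'g_{0}$ with $v\in W_{T}$, and this element lies in $G^{\leq k-1}$.
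\end{proof}

\section{The extended situation}\label{extended}

We can now prove van der Lek's conjecture.

\begin{thm}\label{main}
For every generalised Cartan matrix, the space $Y$ is aspherical. Hence $Y/\widetilde{W}$ is a classifying space for the extended Artin group $G$.
\end{thm}

It remains only to remove the connectedness assumption from Section~\ref{affine}.

\begin{lem}\label{product}
Proposition~\ref{local} holds for cosets of any spherical type.
\end{lem}

\begin{proof}
Let $T$ have components $T_{1},\dots,T_{m}$, and let $\B_{1},\dots,\B_{m}\subset G$ be the images of their affine braid groups. These subgroups commute with one another, and $G_{T}=\Lambda\B_{1}\cdots\B_{m}$. Each $\B_{a}$ changes an object only near $Z_{T_{a}}$.

Fix $g_{0}\in G^{\leq k}$, and take $b_{a}\in\B_{a}$. Then $b_{1}\cdots b_{m}g_{0}$ lies in $G^{\leq k}$ exactly when every $b_{a}g_{0}$ does. Its value of $x^{k}$ agrees on $T_{a}$ with that of $b_{a}g_{0}$. Moreover $\xb(G_{T}g_{0})$ agrees on $T_{a}$ with $\xb(G_{T_{a}}g_{0})$.

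For (C), every negative vertex $G_{T\setminus\{i\}}g$ with $i\in T_{a}$ contains a negative vertex of $G_{T_{a}}g_{0}$. So for fixed $a$ these vertices form a connected graph. Two vertices belonging to different components, represented by $b_{a}g_{0}$ and $b_{a'}g_{0}$, share the element $b_{a}b_{a'}g_{0}\in G^{\leq k}$.

For the other two parts write $D=G_{J}g_{0}$ with $g_{0}\in G^{\leq k}$. Condition (K) follows by applying the connected case to each inclusion $G_{J\cap T_{a}}g_{0}\subset G_{T_{a}}g_{0}$.

For (iii), suppose that $b_{1}\cdots b_{m}g_{0}\in G^{\leq k-1}$. Apply the connected case to the cosets of $G_{J\cap T_{a}}$ and $G_{T_{a}}$ through $\bigl(\prod_{a'\neq a}b_{a'}\bigr)g_{0}$. This allows us to replace $b_{a}$ by an element of $\B_{a}\cap G_{J}$. Doing so for each $a$ in turn produces an element of $D\cap G^{\leq k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
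Write $\Pc_{k}=\Pc(G^{\leq k})$. By Lemma~\ref{product}, the height datum $(G^{\leq k},x^{k})$ with $\rho=\delta_{k0}$ satisfies (C) and (K) for every $k\geq0$.

Let $k\geq1$. The poset $\Pc_{k-1}$ is closed upwards, and consists of cosets of height zero in $\Pc_{k}$. By part (iii) of Proposition~\ref{local} and Lemma~\ref{product}, it is also closed downwards among those cosets. It is therefore a union of components of the height zero subposet. By Proposition~\ref{morse}(ii), the inclusion $\Pc_{k-1}\to\Pc_{k}$ is a homotopy equivalence onto a union of components.

The increasing union of the $\Pc_{k}$ is $\Pc$, which is connected. Also $\Pc_{0}$ is non-empty, since it contains $\Lambda$. Hence $\Pc_{0}\to\Pc$ is a homotopy equivalence, and in particular $\Pc_{0}$ is connected. It is contractible by Proposition~\ref{morse}(i). The theorem now follows from Proposition~\ref{nerve}.
\end{proof}

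\begin{cor}\label{elliptic}
\begin{enumerate}[label=\upshape(\roman*)]
\item Every extended Artin group is torsion-free and has finite cohomological dimension.
\item Let $\mathring{\Phi}$ be a finite reduced root system with coroot lattice $\mathring{Q}^{\vee}$, and let $\mathcal{E}$ be a complex elliptic curve. Then the complement in $\mathcal{E}\otimes\mathring{Q}^{\vee}$ of the kernels of the roots is aspherical.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) holds because $Y/\widetilde{W}$ is an aspherical manifold. For (ii) we may assume that $\mathring{\Phi}$ is irreducible, and take its untwisted affine matrix. Then $Y$ is the product of $\C$ with the space of pairs $(\zeta,\tau)$ such that
\[
\zeta\in\mathring{Q}^{\vee}\otimes\C,\qquad\operatorname{Im}\tau>0,\qquad\alpha(\zeta)\notin\Z+\Z\tau\ \text{ for all }\alpha\in\mathring{\Phi}.
\]
Writing $\zeta=\zeta_{1}+\tau\zeta_{2}$ with $\zeta_{1},\zeta_{2}$ real trivialises this space over the upper half-plane. So each fibre is aspherical. The fibre over $\tau$ is a covering space of the required complement for $\mathcal{E}=\C/(\Z+\Z\tau)$.
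\end{proof}

The proof also determines the kernel of our action in the double affine case.

\begin{cor}
If $g\in G$ fixes $\Oc_{\infty}$, then $g\in\Lambda$. For matrices of affine type, the action of $G$ in Proposition~\ref{acts} is faithful.
\end{cor}

\begin{proof}
Both $\Lambda$ and $\Lambda g$ have type $\emptyset$ and height zero in the connected poset $\Pc_{0}$. They coincide by Proposition~\ref{morse}(i). If $X_{\lambda}$ acts trivially, then its line bundle has degree zero on every curve. By \eqref{intersection}, this means that $\alpha_{j}(\lambda)=0$ for all $j\in I$ and $\sum_{i}\lambda_{i}=0$. In affine type the first condition makes $\lambda$ a multiple of a positive combination of the simple coroots, and the second then forces $\lambda=0$.
\end{proof}

It would be interesting to know whether the actions on quantum toroidal algebras constructed in \cite{Lau} are faithful as well. Our argument does not decide this, since it relies on the cohomological grading of $\D$.

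\end{document}
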